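\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,framed,multirow}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ISA}{\mathrm{SA}^{-1}}
\newcommand{\LCP}{\mathrm{LCP}}
\newcommand{\BWT}{\mathrm{BWT}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\ILF}{\mathrm{LF}^{-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathtt{1}}
\newcommand{\zero}{\mathtt{0}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Strata}{\mathcal{Z}}
\newcommand{\Known}{\mathrm{Kn}}
\newcommand{\mass}{\mathrm{mass}}
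\newcommand{\cnt}{\mathsf{count}}
\newcommand{\bin}{\mathrm{bin}}

\begin{document}

\title{Nearly Log-Squared Lower Bounds\\ for Dynamic String Queries and Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast the standard queries of text indexing can be answered when the text changes. For a static text in compressed space, Kempa and Kociumaka [SODA 2026] showed that each of these queries takes either $\Theta(\frac{\log n}{\log\log n})$ or $\Theta(\log\log n)$ time. Under updates, suffix array queries can be answered in polylogarithmic time, but no superlogarithmic lower bound was known for them. The underlying geometric problem, unweighted dynamic range counting in the plane, was itself not settled. We prove the following unconditional cell-probe lower bounds.
\begin{itemize}
\item A data structure that maintains a binary text under substitutions, with polylogarithmic update time, needs $\Omega\big(\frac{\log^2 n}{(\log\log n)^5}\big)$ time for each of the suffix array (SA), inverse suffix array, longest common prefix (LCP) array, Burrows--Wheeler transform (BWT), LF, and inverse LF queries.
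\item The same bound holds for dynamic two-dimensional range counting, even if only the parity of the count is required, and for dynamic range selection. This improves the $\widetilde\Omega(\log^{3/2} n)$ bound of Larsen, Weinstein, and Yu [STOC 2018] and is optimal up to a factor $(\log\log n)^3$. For update time $t_u\ge 2^{\log^{\epsilon} n}$, we obtain the tight bound $\Omega((\log n/\log t_u)^2)$ for range counting.
\end{itemize}
The bounds allow unlimited space and randomization with error probability $\frac13$. Our main tool is a problem-independent theorem on simulating queries when the set of modified memory cells is unknown. It makes cell sampling applicable to short queries with one-bit answers, without the square-root loss of the earlier approach.
\end{abstract}

\begin{table}[h]
\centering
\begin{tabular}{lccc}
\toprule
\textbf{Query} & \textbf{Previous Lower Bound} & \textbf{New Lower Bound} & \textbf{Upper Bound}\\
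\midrule
SA, LCP, BWT & -- & \multirow{2}{*}{$\Omega\big(\frac{\log^2 n}{(\log\log n)^5}\big)$} & $\bigO(\log^4 n)$ \cite{KK22}\\
$\ISA$, LF, $\ILF$ & -- & & $\log^{\bigO(1)} n$ \cite{KK22}\\
\midrule
Range parity, counting & \multirow{2}{*}{$\widetilde\Omega(\log^{3/2} n)$ \cite{LWY18}} & \multirow{2}{*}{$\Omega\big(\frac{\log^2 n}{(\log\log n)^5}\big)$} & $\bigO\big((\frac{\log n}{\log\log n})^2\big)$ \cite{Nek09,HM14}\\
Range selection & & & $\bigO\big((\frac{\log n}{\log\log n})^2\big)$ \cite{BGJS11}\\
\bottomrule
\end{tabular}
\caption{Query time under polylogarithmic update time and word size $\Theta(\log n)$. A dash means that we know of no earlier superlogarithmic bound. The notation $\widetilde\Omega$ hides powers of $\log\log n$.}\label{tab:bounds}
\end{table}

\section{Introduction}\label{sec:intro}

Most text indexes are built around a few arrays derived from the lexicographic order of suffixes: the suffix array, its inverse, the LCP array, and the Burrows--Wheeler transform. For static texts, the cost of accessing these arrays is well understood. They can be stored in $\bigO(\delta\log^{\bigO(1)} n)$ space, where $\delta$ is the substring complexity of the text~\cite{GNP20,KK23}. Kempa and Kociumaka~\cite{KK26a} determined the optimal query time in that space. It is $\Theta(\frac{\log n}{\log\log n})$ for SA, $\ISA$, LCP, and longest common extension (LCE) queries, as it is for random access~\cite{VY13}. It is $\Theta(\log\log n)$ for BWT, LF, and several related queries.

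The collections that motivate this work, such as source repositories and genome databases, are continually edited. A single substitution can change $\Theta(n)$ entries of the suffix array, so a dynamic index must represent it implicitly. The following \emph{upper bounds} are known with polylogarithmic update time.
\begin{itemize}
\item LCE queries, and hence random access, take $\bigO(\log n)$ time with high probability~\cite{GKKLS18}.
\item SA queries take $\bigO(\log^4 n)$ time~\cite{KK22}. LCP and BWT queries reduce to a constant number of SA and LCE queries. The $\ISA$, LF, and $\ILF$ queries reduce to them by binary search.
\item Two-dimensional range counting and selection, which underlie suffix array queries, take $\bigO((\frac{\log n}{\log\log n})^2)$ time~\cite{Nek09,HM14,BGJS11}.
\end{itemize}

The \emph{lower bounds} are much weaker. We know of no bound that separates dynamic SA queries from dynamic LCE queries. Even for range counting, the optimal exponent of $\log n$ has been open. P\u{a}tra\c{s}cu~\cite{Pat07} proved an $\Omega((\frac{\log n}{\log\log n})^2)$ bound in the group model. Larsen~\cite{Lar12} proved it in the cell-probe model for points with $\Theta(\log n)$-bit weights. Without weights, the best bound that we know of is $\widetilde\Omega(\log^{3/2} n)$, due to Larsen, Weinstein, and Yu~\cite{LWY18}. This leaves the following question.

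\begin{center}
\emph{Do suffix array queries, and the range queries beneath them, need about $\log^2 n$ time under updates?}
\end{center}

\paragraph{Our Results}

We show that they do (see Table~\ref{tab:bounds}). Throughout, $w\ge\log n$ is the word size, $t_u$ is the worst-case update time, and $t_q$ is the worst-case query time. All results hold in the cell-probe model, with no restriction on space or preprocessing time. They also hold for randomized data structures that answer each query correctly with probability at least $\frac23$.

\begin{theorem}\label{th:main-strings}
Consider a data structure that maintains a text $T\in\{\zero,\one\}^n$ under single-character substitutions and supports any one of the following queries:
\begin{itemize}
\item suffix array or inverse suffix array queries,
\item LCP array queries,
\item BWT queries,
\item LF or inverse LF queries.
\end{itemize}
If $w t_u=\log^{\bigO(1)} n$, then $t_q=\Omega\big(\frac{\log^2 n}{(\log\log n)^5}\big)$. For every constant $\epsilon>0$, this holds even if the text satisfies $\delta=\bigO(n^\epsilon)$ at all times.
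\end{theorem}

Updates therefore rearrange the static classification of~\cite{KK26a}. SA and LCE queries have the same static complexity, but their dynamic complexities differ by a factor of at least $\log^{1-o(1)} n$. BWT and LF queries are exponentially faster than LCE queries in the static setting, and they become slower than LCE queries in the dynamic one.

\paragraph{Lower Bounds for Range Queries}

Theorem~\ref{th:main-strings} follows by a reduction from our main technical result.

\begin{theorem}\label{th:main-range}
Consider a data structure that supports insertions of up to $n$ points into the plane and, given a point $q$, returns the parity of the number of points dominated by $q$.
\begin{enumerate}
\item If $w t_u=\log^{\bigO(1)} n$, then $t_q=\Omega\big(\frac{\log^2 n}{(\log\log n)^5}\big)$.
\item If $w t_u\ge 2^{\log^{\epsilon} n}$ for a constant $\epsilon>0$, then $t_q=\Omega\big((\frac{\log n}{\log (wt_u)})^2\big)$.
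\end{enumerate}
The same bounds hold for range counting and for range selection.
\end{theorem}

For $w=\Theta(\log n)$, the second bound is matched for parity and counting by a two-dimensional range tree of degree $t_u^{1/3}$. Two gaps remain. With polylogarithmic updates, our bound for range queries is a factor $(\log\log n)^3$ below the upper bound. For string queries, the upper bounds cited above are larger than our bound by polylogarithmic factors.

\paragraph{Related Work}

We use the chronogram method of Fredman and Saks~\cite{FS89} together with cell sampling~\cite{PTW10}. This combination is due to Larsen~\cite{Lar12}. His argument needs answers with $\Omega(\log n)$ bits of entropy. Larsen, Weinstein, and Yu~\cite{LWY18} handled one-bit answers by polynomial approximation, at the cost of a square root. Recently, Ko~\cite{Ko26} reached $\Omega((\frac{\log n}{\log\log n})^2)$ for a Boolean problem, the inner-product version of the multiphase problem, where each query refers to a long random vector. To our knowledge, that technique has not been extended to range counting, whose queries have only $\bigO(\log n)$ bits.

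Several parts of our proof adapt known ideas. Lemma~\ref{lm:absorb} resembles the fingerprint construction of the container method~\cite{BMS15,ST15}. The repeated halving in Lemma~\ref{lm:hidden} is in the spirit of the improved sunflower lemma~\cite{ALWZ21}. Lemma~\ref{lm:hard} is a variant of the butterfly and grid arguments of~\cite{Pat11,Lar12}. Our string reduction encodes a coordinate as the length of a run of zeros, as in~\cite{KK26a}. A reduction from range parity to range selection appears in~\cite{LWY18}.

For static strings, further cell-probe lower bounds are known for random access in almost all parameter regimes~\cite{DK26} and for suffix arrays in compact space~\cite{KK26b}. For dynamic suffix arrays, \cite{KK22} gives a conditional lower bound when the much stronger copy-paste update is allowed.

\paragraph{Organization of the Paper}

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:sim} proves the simulation theorem. Section~\ref{sec:range} applies it to range queries, and Section~\ref{sec:strings} gives the reduction to string queries.

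\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Definitions}

We write $[a\dd b]$ and $[a\dd b)$ for integer intervals, and $\log$ for the binary logarithm. A point $(x,y)$ \emph{dominates} $(x',y')$ if $x'\le x$ and $y'\le y$. For a finite set $\Q$, we denote by $\mu$ the uniform measure on $\Q$, and by $\E_q$ the average over $q\in\Q$.

\begin{theorem}[Azuma's inequality]\label{th:azuma}
If $Y_1,\dots,Y_k$ is a martingale difference sequence with $|Y_i|\le a_i$, then $\Pr[\sum_i Y_i\ge s]\le\exp(-s^2/(2\sum_i a_i^2))$ for every $s>0$.
\end{theorem}

\subsection{Suffix Arrays}

\begin{definition}\label{def:arrays}
Let $T[1\dd n]$ be a text, and identify position $0$ with $n$.
\begin{itemize}
\item $\SA[i]$ is the starting position of the $i$th smallest suffix of $T$. We call $i$ the \emph{rank} of that suffix. The inverse permutation is $\ISA$.
\item For $i\ge2$, $\LCP[i]$ is the length of the longest common prefix of the suffixes of ranks $i-1$ and $i$.
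\item $\BWT[i]=T[\SA[i]-1]$ and $\LF[i]=\ISA[\SA[i]-1]$. The inverse permutation of $\LF$ is $\ILF$.
\end{itemize}
\end{definition}

The \emph{substring complexity} $\delta$ of $T$ is the maximum over $k\ge1$ of the number of distinct length-$k$ substrings of $T$ divided by $k$.

\subsection{Model of Computation}

We use the cell-probe model~\cite{Yao81}. A \emph{memory} assigns a $w$-bit word to each $w$-bit address, and we identify a cell with its address. The time of an operation is the number of cells that it reads or writes. The initial memory is arbitrary.

We only ask a single query, after all updates, so we may assume that queries do not write. A deterministic query algorithm with time $t$ is then a decision tree for each query. We complete these trees so that every sequence of words read leads to exactly $t$ probes and an output. We encode parities as signs in $\{-1,+1\}$.

\section{Technical Overview}\label{sec:overview}

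\subsection{Overview of the Lower Bound for Range Queries}

The updates are grouped into epochs of geometrically decreasing size. There are $\log^{1-o(1)} n$ epochs, and we want each of them to account for $\log^{1-o(1)} n$ probes of a random query. Fix an epoch, and let $C$ be the set of cells last written in it. An encoder wants to help a decoder, who knows all other epochs, to answer queries. The message must be much shorter than the epoch.

Apart from the few cells written later, which can be sent, the decoder knows the contents of every cell outside $C$. Suppose that the encoder sends a random $1/B$ fraction of $C$, and that a query makes only $\tau$ probes to $C$. With probability at least $B^{-\tau}$, the decoder then has everything that this query reads. The obstacle is that he does not know $C$. When the query reaches a cell that was not sent, he cannot tell whether its old contents are still valid. Correct simulations can be vastly outnumbered by incorrect ones. We remove this obstacle using two observations.

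\begin{description}
\item[\normalfont\itshape Observation: A set with a short description contains few unexpected cells of $C$.]
We build a set $A$ of suspicious cells, known to the decoder. If some short message lets him compute a set $F$ containing many cells of $C\setminus A$, then we record this message and add $F$ to $A$. The records are short compared with the number of cells they capture, so their total length stays small. When the process stops, the encoder can afford to list $F\cap C\setminus A$ for \emph{every} such set $F$. The set $A$ is not much larger than $C$, so it can be sent in full when we analyze the preceding, larger epoch. Hence each probe to $A\cup C$ is charged to only one epoch.

\item[\normalfont\itshape Observation: Each round of listing halves the number of undetected probes.]
The decoder simulates all queries and computes the set $F$ of frequently requested cells. The encoder lists $F\cap C\setminus A$, the decoder repeats the simulation with this knowledge, and so on. Call a probe to $C$ \emph{hidden} if the decoder cannot yet recognize it. In each round, we multiply the weight of a simulation by a small factor $\alpha$ at each hidden probe, and by a further factor $K\ge\alpha^{-2}$ if the probe will still be hidden in the next round. Probes of the second kind go to rarely requested cells, so the total weight barely grows. The correct simulations are among those being weighted. It follows that, on average, at most about half of their hidden probes stay hidden. After $\bigO(\log t_q)$ rounds, most correct simulations have none.
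\end{description}

The decoder thus obtains mostly correct answers for a set of queries of density $B^{-\bigO(\tau)}$. We choose the sample so that this set is also evenly spread over the plane. If $\tau$ is small, such a set of answers depends on more independent bits than the message contains, which is impossible.

\subsection{Overview of the Lower Bounds for String Queries}

Each potential point $(x,y)$ is represented by a run of zeros whose length encodes $x$, followed by a code of $y$. One substitution activates the point. The suffixes that start with exactly $v$ zeros then list, in the order of $y$, the active points on one side of a vertical line. Between consecutive values of $y$ we place long groups of filler suffixes. A fixed rank always falls inside the same group, at an offset determined by a range count. Even and odd fillers are made to look different to each query.

\section{Simulating Queries on a Partially Known Memory}\label{sec:sim}

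\subsection{Problem Definition}

Fix a finite set $\Q$ of queries and a deterministic algorithm $\Alg$ that makes exactly $t$ probes and outputs a sign. Fix also a family $\Strata$ of nonempty subsets of $\Q$, called \emph{strata}, which is the union of at most $d$ partitions of $\Q$.

\begin{framed}
\noindent\textsc{Simulation from a Short Message}
\begin{description}
\item[Input:] The encoder and the decoder know a memory $M_0$ and a set $D$ of cells. The encoder also knows a memory $M$ and a set $C$ of at most $N$ cells such that $C\cap D=\emptyset$ and $M$ agrees with $M_0$ outside $C$.
\item[Output:] From a single message of the encoder, the decoder computes a function $\omega:\Q\to\mathbb{R}$ that is correlated with the output of $\Alg$ on $M$.
\end{description}
\end{framed}

The \emph{true run} of a query $q$ is the execution of $\Alg$ for $q$ on $M$. Throughout this section, $\tau>0$ is a real number, and $K$ and $R$ are positive integers satisfying $t,R\le 2^w$ and
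\begin{equation}\label{eq:params}
K\ge\max\{(1000t)^2,\,3tR\},\qquad
t\cdot\Big(\frac{\ln(1000t)}{\ln K}\Big)^{R}\le\frac1{200},\qquad
|\Strata|\le\frac{N}{K^{3R+7}}.
\end{equation}
We set $\alpha=1/(1000t)$, $B=K^{2R+4}$, and $\Gamma_r=N/K^{R+1-r}$ for $r\in[0\dd R]$. Note that $\Gamma_0\ge 1$.

\begin{definition}[Admissible function]\label{def:admissible}
A function $\omega:\Q\to\mathbb{R}$ is \emph{admissible} if $|\omega(q)|\le B^{100\tau}$ for every $q\in\Q$, and $\E_q[|\omega(q)|\,\ind_Z(q)]\le 300d\,\mu(Z)$ for every $Z\in\Strata$.
\end{definition}

\begin{theorem}\label{th:sim}
There is a decoder that maps $M_0$, $D$, and any message to an admissible function $\omega$, and has the following property. For every input, there is a set $X$ of cells with
\[
C\subseteq X,\qquad X\cap D=\emptyset,\qquad |X|\le K^{R+2}N,
\]
for which the following holds. Suppose that the true run of a uniformly random query makes at most $\tau$ probes to $X$ in expectation. Let $f:\Q\to\{-1,+1\}$ agree with the output of the true run on at least $60\%$ of the queries. Then some message of $\bigO(wN/K)$ bits gives $\E_q[\omega(q)f(q)]\ge\frac1{10}$.
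\end{theorem}

\subsection{Stages}

Let $A$ be a set of cells disjoint from $D$, and let $X=A\cup C$.

\begin{definition}[Sample]\label{def:sample}
A \emph{sample} for $A$ is a sequence $\lambda=(\lambda_1,\dots,\lambda_t)$ of functions $X\to\{0,1,B\}$ with at most $\Gamma_0$ nonzero values in total. Its \emph{listing} consists of the tuples $(s,c,\lambda_s(c),M[c])$ with $\lambda_s(c)\neq0$, and takes $\bigO(w\Gamma_0)$ bits.
\end{definition}

A \emph{run} before step $s\in[1\dd t]$ consists of a query, the $s-1$ words that it has read, and a weight. The algorithm $\Alg$ determines which cell the run \emph{requests} at step $s$. A \emph{population} is a multiset of runs. The \emph{initial population} has one run of weight $1/|\Q|$ for each query. Runs of weight zero are discarded.

Given $A$ and $\lambda$, we define sets of cells $F_{0,s}\subseteq F_{1,s}\subseteq\dots\subseteq F_{R,s}$ for every $s\in[1\dd t]$, starting with $F_{0,s}=\emptyset$. Let
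\[
\Known_{r,s}=A\cup(C\cap F_{r,s}),\qquad
G_r=\Big(C\cap\bigcup_{s=1}^{t}F_{r,s}\Big)\setminus A.
\]
The cells of $C\setminus\Known_{r,s}$ are called \emph{$(r,s)$-hidden}.

\begin{definition}[Stage]\label{def:stage}
\emph{Stage} $r\in[0\dd R)$ starts from the initial population and performs the following for $s=1,\dots,t$.
\begin{enumerate}
\item Let $\Phi$ be the total weight of the population. The set $F_{r+1,s}$ consists of $F_{r,s}$ and all cells that are requested by runs of total weight greater than $\Phi/(KN)$.
\item Each run is advanced according to the cell $c$ that it requests.
\begin{enumerate}
\item If $c\in\Known_{r,s}$, the run reads $M[c]$, and its weight is multiplied by $\lambda_s(c)$.
\item Otherwise, the run reads $M_0[c]$ and keeps its weight.
\item If $c$ is $(r,s)$-hidden, then in addition to (b) we create a copy of the run that reads $M[c]$ instead. The weight of the copy is multiplied by $\alpha\lambda_s(c)$ if $c\in F_{r+1,s}$, and by $\alpha K\lambda_s(c)$ otherwise.
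\end{enumerate}
\end{enumerate}
The \emph{guided runs} are obtained from the initial population by applying only rules (a) and (b), with $r=R$, for $s=1,\dots,t$. Each query has at most one guided run.
\end{definition}

\begin{lemma}\label{lm:basic}
For every $A$ and every sample $\lambda$ for $A$, the following holds.
\begin{enumerate}
\item $|F_{r,s}|\le rKN$.
\item For a fixed input and a fixed $A$, the sets $F_{r,s}$ and all populations before step $s$, including the guided runs, are determined by $\lambda_1,\dots,\lambda_{s-1}$.
\item From $M_0$, $A$, the listing of $\lambda$, and $G_r$, the decoder can compute all sets $F_{r+1,s}$ if $r<R$, and the guided runs if $r=R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fewer than $KN$ cells are added to $F_{r,s}$ in one stage, which gives the first claim. The second follows by induction on $s$ and, for a fixed $s$, on $r$.

For the third claim, the decoder executes the stages $r'\le r$ in order. At the start of stage $r'$, he knows every $F_{r',s}$, and hence also $\Known_{r',s}=A\cup(G_r\cap F_{r',s})$. He can apply rule (a), because $M[c]$ is in the listing whenever the run is not discarded. He can clearly apply rule (b). Rule (c) has an effect exactly when $c\notin\Known_{r',s}$ and $\lambda_s(c)\ne0$. Indeed, such a cell lies in $X\setminus A\subseteq C$, so it is hidden. Its contents are again in the listing. The guided runs are computed in the same way.
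\end{proof}

\subsection{Choosing the Set of Suspicious Cells}

\begin{lemma}\label{lm:absorb}
There is a set $A$ disjoint from $D$ such that:
\begin{enumerate}
\item $|A\cup C|\le K^{R+2}N$,
\item the decoder can recover $A$ from $M_0$, $D$, and $\bigO(wN/K)$ further bits, and
\item every sample for $A$ satisfies $|G_R|\le N/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $A=\emptyset$. While some sample $\lambda$ for the current $A$ satisfies $|G_r|>\Gamma_r$ for some $r\in[1\dd R]$, do the following.
\begin{enumerate}
\item Take the smallest such $r$ for this sample.
\item Write a record consisting of $r$, the listing of $\lambda$, and $G_{r-1}$.
\item Add all cells of $\bigcup_s F_{r,s}\setminus D$ to $A$.
\end{enumerate}
By Lemma~\ref{lm:basic}, a decoder who knows the current $A$ can perform the last step using the record. Hence the records determine the final set $A$.

Since $r$ is minimal and $G_0=\emptyset$, we have $|G_{r-1}|\le\Gamma_{r-1}$. The record thus takes $\bigO(w\Gamma_{r-1})=\bigO(w\Gamma_r/K)$ bits. The iteration moves all of $G_r$ from $C\setminus A$ into $A$, because $C\cap D=\emptyset$. So it shrinks $C\setminus A$ by more than $\Gamma_r$. As $|C|\le N$, the records take $\bigO(wN/K)$ bits in total, and there are at most $N/\Gamma_1=K^R$ iterations.

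Each iteration adds at most $tRKN$ cells. Therefore $|A\cup C|\le(tRK^{R+1}+1)N\le K^{R+2}N$. When the loop ends, every sample satisfies $|G_R|\le\Gamma_R=N/K$.
\end{proof}

From now on, $A$ is the set from Lemma~\ref{lm:absorb}, and $X=A\cup C$. These sets depend on neither $\tau$ nor $f$.

\subsection{Choosing the Sample}

We choose $\lambda_1,\dots,\lambda_t$ at random, one after another. By Lemma~\ref{lm:basic}, the guided runs before step $s$ are determined by the earlier choices. Let $\nu_s(Z)$ be the total weight of those runs whose query lies in the stratum $Z$. Let $\nu_s(Z,c)$ be the part of this weight that requests the cell $c$. We write $\nu_{t+1}(Z)$ for the weight after the last step.

A cell $c\in X$ is \emph{hot} at step $s$ if $\nu_s(Z,c)>\nu_s(Z)/(tB)$ for some $Z\in\Strata$. The other cells of $X$ are \emph{cold}. We set $\lambda_s(c)=1$ for all hot cells. We pad the cold cells with dummy elements until their number is divisible by $B$, and choose a uniformly random subset containing exactly a $1/B$ fraction of them. We set $\lambda_s(c)=B$ for the chosen cold cells and $\lambda_s(c)=0$ for the remaining ones. Thus
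\begin{equation}\label{eq:unbiased}
\E[\lambda_s(c)\mid\lambda_1,\dots,\lambda_{s-1}]=1\qquad\text{for every }c\in X.
\end{equation}

\begin{lemma}\label{lm:sample}
The sequence $\lambda$ is always a sample for $A$. Moreover, $\E[\nu_{t+1}(Z)^2]\le e\,\mu(Z)^2$ for every $Z\in\Strata$.
\end{lemma}
\begin{proof}
The proof consists of two steps.
\begin{enumerate}
\item At each step, at most $|\Strata|\,tB\le N/K^{R+2}$ cells are hot, and at most $\lceil|X|/B\rceil\le 2N/K^{R+2}$ cold cells are chosen. In total, $\lambda$ has at most $3tN/K^{R+2}\le\Gamma_0$ nonzero values.

\item Condition on $\lambda_1,\dots,\lambda_{s-1}$. We have $\nu_{s+1}(Z)=\sum_c\nu_s(Z,c)\,g(c)$, where $g(c)=\lambda_s(c)$ for $c\in\Known_{R,s}$ and $g(c)=1$ otherwise. By~\eqref{eq:unbiased}, the mean of $\nu_{s+1}(Z)$ is $\nu_s(Z)$. Only cold cells contribute to its variance. Their multipliers have variance at most $B$ and nonpositive covariances. Hence the variance is at most
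\[
B\sum_{c\text{ cold}}\nu_s(Z,c)^2\le B\cdot\frac{\nu_s(Z)}{tB}\cdot\nu_s(Z)=\frac{\nu_s(Z)^2}{t}.
\]
So $\E[\nu_{s+1}(Z)^2]\le(1+\frac1t)\,\E[\nu_s(Z)^2]$. The claim follows from $\nu_1(Z)=\mu(Z)$.\qedhere
\end{enumerate}
\end{proof}

Let $c_s(q)$ be the cell probed at step $s$ of the true run of $q$. It does not depend on $\lambda$. Define
\[
W(q)=\prod_{s:\,c_s(q)\in X}\lambda_s(c_s(q)),\qquad
h_r(q)=|\{s: c_s(q)\text{ is $(r,s)$-hidden}\}|.
\]
By~\eqref{eq:unbiased}, $\E[W(q)]=1$ for every $q$. For a function $Y$ of $q$ and $\lambda$, let
\[
\widetilde\E[Y]=\E_q\,\E_\lambda[W(q)\,Y(q,\lambda)].
\]
This is the expectation under a probability measure on pairs $(q,\lambda)$, and $q$ is uniform under this measure.

\begin{lemma}\label{lm:hidden}
It holds $\widetilde\E[h_R]\le\frac1{100}$.
\end{lemma}
\begin{proof}
Fix a stage $r\in[0\dd R)$. The proof proceeds in three steps.
\begin{enumerate}
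\item First, we bound the total weight. Condition on $\lambda_1,\dots,\lambda_{s-1}$. This fixes the population before step $s$, its total weight $\Phi$, and the sets $F_{r,s}$ and $F_{r+1,s}$. By~\eqref{eq:unbiased}, rules (a) and (b) preserve the total weight in expectation. The copies created at cells of $F_{r+1,s}$ have expected total weight at most $\alpha\Phi$. Each of the at most $N$ hidden cells outside $F_{r+1,s}$ is requested by weight at most $\Phi/(KN)$. The copies created at these cells thus have expected total weight at most $\alpha K\cdot N\cdot\Phi/(KN)=\alpha\Phi$. Consequently, the expected total weight at the end of the stage is at most $(1+2\alpha)^t\le e^{0.002}$.

\item Next, we locate the true run of $q$ in the population. If $c_s(q)\notin X$, then $M$ and $M_0$ agree on this cell, and the true run continues by rule (b). If $c_s(q)\in\Known_{r,s}$, it continues by rule (a). Otherwise, the cell is $(r,s)$-hidden, and the true run continues as the copy of rule (c). In this last case, it gains the factor $K$ exactly when the cell is also $(r+1,s)$-hidden. Every $(r+1,s)$-hidden cell is $(r,s)$-hidden, so the final weight of the true run is
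\[
\frac1{|\Q|}\,W(q)\,\alpha^{h_r(q)}K^{h_{r+1}(q)}.
\]
Summing over $q$ and using the first step, we obtain $\widetilde\E[\alpha^{h_r}K^{h_{r+1}}]\le e^{0.002}$.

\item By Jensen's inequality, $\widetilde\E[h_{r+1}]\ln K-\widetilde\E[h_r]\ln(1/\alpha)\le0.002$. Let $\rho=\ln(1/\alpha)/\ln K$, which is at most $\frac12$ by~\eqref{eq:params}. Then $\widetilde\E[h_{r+1}]\le\rho\,\widetilde\E[h_r]+0.002$. Since $h_0\le t$, we conclude that $\widetilde\E[h_R]\le\rho^Rt+0.004\le0.01$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The Decoder}

\begin{proof}[Proof of Theorem~\ref{th:sim}]
The message consists of the following components:
\begin{enumerate}
\item the description of $A$ from Lemma~\ref{lm:absorb},
\item the listing of $\lambda$, and
\item the set $G_R$.
\end{enumerate}
By Lemmas~\ref{lm:absorb} and~\ref{lm:sample}, it has $\bigO(wN/K)$ bits for every outcome of $\lambda$.

The decoder computes the guided runs using Lemma~\ref{lm:basic}. Let $V(q)/|\Q|$ be the final weight of the guided run of $q$, with $V(q)=0$ if that run was discarded. Call a stratum $Z$ \emph{overloaded} if $\nu_{t+1}(Z)>300d\,\mu(Z)$, and let $O$ be the union of the overloaded strata. The decoder sets $\omega(q)=0$ if $q\in O$ or $V(q)>B^{100\tau}$. Otherwise, he sets $\omega(q)$ to $V(q)$ times the output of the guided run. On a malformed message, he outputs the zero function. The result is always admissible.

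It remains to bound the correlation. By~\eqref{eq:unbiased}, $\E[V(q)]=1$ for every $q$. By Lemma~\ref{lm:sample},
\[
\E_\lambda\E_q[V(q)\ind_O(q)]
\le\sum_{Z\in\Strata}\frac{\E[\nu_{t+1}(Z)^2]}{300d\,\mu(Z)}
\le\frac{e}{300d}\sum_{Z\in\Strata}\mu(Z)\le\frac1{100}.
\]
Call the pair $(q,\lambda)$ \emph{good} if $h_R(q)=0$, the true run of $q$ makes at most $100\tau$ probes to $X$, and its output is $f(q)$. By Lemma~\ref{lm:hidden}, Markov's inequality, and the assumption on $f$, we have $\widetilde\E[\ind_{\rm good}]\ge1-0.01-0.01-0.4=0.58$.

If $h_R(q)=0$, then the guided run of $q$ follows the true run until it ends or is discarded, and $V(q)=W(q)$. For a good pair, moreover, $W(q)\le B^{100\tau}$. Checking the four cases, according to whether the pair is good and whether $q\in O$, we obtain
\[
\omega(q)f(q)\ge 2W(q)\ind_{\rm good}-V(q)-V(q)\ind_O(q).
\]
Hence $\E_\lambda\E_q[\omega(q)f(q)]\ge2\cdot0.58-1-0.01>\frac1{10}$. Some outcome of $\lambda$ achieves at least this value, and the encoder sends the corresponding message.
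\end{proof}

\section{Range Queries}\label{sec:range}

\subsection{Problem Definition}

Let $L\ge1$ and $U=2^L$. For $a\in[0\dd2^\ell)$, let $\mathrm{rev}_\ell(a)$ be the number obtained by reversing the $\ell$-bit representation of $a$. For $\ell\in[1\dd L]$, define the bit-reversal point set
\[
H_\ell=\{(a\cdot2^{L-\ell},\ \mathrm{rev}_\ell(a)\cdot2^{L-\ell}):a\in[0\dd2^\ell)\}.
\]
The \emph{candidates} are the elements of the disjoint union of $H_1,\dots,H_L$. There are fewer than $2U$ of them. Initially, all candidates are inactive.

\begin{framed}
\noindent\textsc{Dynamic Range Parity}
\begin{description}
\item[Update:] Activate a given candidate.
\item[Query:] Given $q\in\Q=[0\dd U)^2$, return $(-1)^{\cnt(q)}$, where $\cnt(q)$ is the number of active candidates dominated by $q$.
\end{description}
\end{framed}

\subsection{Lower Bound}

A \emph{box of type} $(j,j')$ is a part of the partition of $\Q$ into $2^j$ columns of equal width and $2^{j'}$ rows of equal height. Its measure is $2^{-j-j'}$. Every box of type $(j,\ell-j)$ contains exactly one point of $H_\ell$, because it fixes the top $j$ bits and the bottom $\ell-j$ bits of $a$.

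For a positive integer $b$ dividing $\ell$, let $\Strata_{\ell,b}$ consist of all boxes of the types $(j,\ell-j-b)$ for $j\in\{b,2b,\dots,\ell-2b\}$. This family is a union of at most $\ell$ partitions, each with $2^{\ell-b}$ parts. For a vector of signs $\xi\in\{-1,+1\}^{H_\ell}$, let $\chi_\xi(q)$ be the product of $\xi_p$ over the points $p\in H_\ell$ dominated by $q$.

\begin{lemma}\label{lm:hard}
Let $\Delta\ge L$ be larger than a suitable absolute constant. Let $b$ divide $\ell$, where $4b\le\ell\le L$ and $2^b\ge\Delta^2$. Let $\omega:\Q\to\mathbb{R}$ satisfy $|\omega(q)|\le\Delta^{\ell/b-3}$ for all $q$, and $\E_q[|\omega(q)|\ind_Z(q)]\le300\ell\,\mu(Z)$ for all $Z\in\Strata_{\ell,b}$. Then, for a uniformly random $\xi$,
\[
\Pr_\xi\Big[\E_q[\omega(q)\chi_\xi(q)]\ge\tfrac1{10}\Big]\le\exp(-2^\ell/\Delta^6).
\]
\end{lemma}
\begin{proof}
For $S\subseteq\Q$, denote $\mass(S)=\E_q[|\omega(q)|\ind_S(q)]$. Then $\mass(\Q)\le300\ell$. For $j\in\{b,2b,\dots,\ell-b\}$, we call the boxes of type $(j,\ell-j)$ the \emph{$j$-tiles}. A tile is \emph{light} if its mass is at most $\theta=300\ell\Delta\,2^{-\ell}$, and \emph{heavy} otherwise. The proof proceeds in three steps.
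\begin{enumerate}
\item First, we discard the queries that have a coordinate smaller than $2^{L-b}$. They form two strips of measure $2^{-b}$. One strip is a union of strata of type $(b,\ell-2b)$, and the other is a union of strata of type $(\ell-2b,b)$. Their total mass is thus at most $600\ell\,2^{-b}\le0.01$. For every $j$, no remaining query lies in the first row or the first column of $j$-tiles.

\item Next, we discard the queries all of whose tiles are heavy. Such a query determines a sequence of heavy tiles, one for each $j$. There are $2^\ell$ choices for the $b$-tile. Given the $j$-tile, the $(j+b)$-tile lies in the unique stratum of type $(j,\ell-j-b)$ that contains the $j$-tile. This stratum has mass at most $300\ell\,2^{b-\ell}$, so it contains at most $2^b/\Delta$ heavy $(j+b)$-tiles. The tiles of one sequence intersect in a box of type $(\ell-b,\ell-b)$. The discarded queries therefore have measure at most
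\[
2^\ell\cdot(2^b/\Delta)^{\ell/b-2}\cdot2^{-2(\ell-b)}=\Delta^{2-\ell/b}.
\]
By the bound on $|\omega|$, their mass is at most $1/\Delta\le0.01$.

\item We assign every remaining query to one of its light tiles. We group the tiles by $j$ and by the parities of their column and row numbers. There are at most $4\ell$ groups. If $\E_q[\omega(q)\chi_\xi(q)]\ge\frac1{10}$, then the queries assigned to some group contribute at least $0.08/(4\ell)=1/(50\ell)$.

Fix a group, and consider its tiles that have an assigned query. For the tile in column $u$ and row $v$, let $Y_{u,v}$ be the contribution of its assigned queries. Let $p_{u,v}$ be the point of $H_\ell$ in the $j$-tile in column $u-1$ and row $v-1$, which exists by the first step. Every query in the tile $(u,v)$ dominates $p_{u,v}$. If such a query dominates $p_{u',v'}$ for a tile $(u',v')$ of the same group, then $u'-1\le u$ and $v'-1\le v$. By the parity condition, $u'\le u$ and $v'\le v$.

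Fix the signs of all points other than the points $p_{u,v}$, and reveal the remaining signs in order of nondecreasing $u+v$. Then $Y_{u,v}$ is the sign of $p_{u,v}$ times a function of the signs revealed earlier. Hence the $Y_{u,v}$ form a martingale difference sequence. Each $|Y_{u,v}|$ is at most the mass of its tile, and the squares of these masses sum to at most $\theta\cdot300\ell$. By Theorem~\ref{th:azuma} and a union bound over the groups, the probability in the statement is at most
\[
4\ell\exp\Big(-\frac{1}{2500\ell^2\cdot600\ell\,\theta}\Big)
=4\ell\exp\Big(-\frac{2^\ell}{4.5\cdot10^8\,\ell^4\Delta}\Big).
\]
Since $\ell\le\Delta$ and $2^\ell\ge\Delta^8$, this is at most $\exp(-2^\ell/\Delta^6)$ for large $\Delta$.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{th:parity}
Consider a data structure for \textsc{Dynamic Range Parity} with word size $w\ge L$, update time $t_u\ge1$, query time $t_q$, and error probability at most $\frac13$. Let $\Delta=wt_u$. Then
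\[
t_q=\Omega\Big(\frac{L^2}{R^3\log^2\Delta}\Big),\qquad\text{where}\qquad
R=\Big\lceil\frac{3\log L}{\log(2+\log\Delta/\log L)}\Big\rceil.
\]
\end{theorem}
\begin{proof}
We may assume that $L$ is sufficiently large. Let $t=t_q\ge1$, $K=\Delta^{10}$, and $b=\lceil(3R+8)\log K\rceil$. If $L<20b$, the claimed bound is $\bigO(1)$ and holds trivially. Otherwise, since $b=\Theta(R\log\Delta)$, it suffices to derive a contradiction from
\begin{equation}\label{eq:assume}
t\le\frac{L^2}{72000\,R\,b^2}.
\end{equation}
The proof proceeds in five steps.
\begin{enumerate}
\item \emph{The hard distribution.} There is one epoch for every multiple $\ell$ of $b$ with $L/2\le\ell\le L$. The number of epochs is at least $L/(3b)$. They are executed in order of decreasing $\ell$. Epoch $\ell$ draws a uniformly random $\xi^\ell\in\{-1,+1\}^{H_\ell}$ and activates, in a fixed order, the points of sign $-1$. Finally, a uniformly random query $q$ is asked. Its correct answer is $f(q)=\prod_\ell\chi_{\xi^\ell}(q)$.

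Fix the random bits of the data structure so that its error probability over the updates and the query is at most $\frac13$. Call an update sequence \emph{accurate} if at least $60\%$ of the queries are answered correctly after it. By Markov's inequality, this happens with probability at least $\frac16$.

\item \emph{The parameters.} For epoch $\ell$, we apply Theorem~\ref{th:sim} with
\[
N=t_u2^\ell,\qquad\Strata=\Strata_{\ell,b},\qquad d=\ell,\qquad\tau=3bt/L.
\]
We check~\eqref{eq:params}. We have $t\le L^2\le\Delta^2$ and $R=\bigO(\log L)$, so $t,R\le2^w$ and the first condition holds. For the second, note that $\log\Delta\ge\log L$ implies
\[
\frac{\ln(1000t)}{\ln K}\le\frac{3\log L}{10\log\Delta}\le\frac1{2+\log\Delta/\log L}.
\]
The $R$th power of the right-hand side is at most $L^{-3}$, and $tL^{-3}\le\frac1{200}$. The third condition holds because $|\Strata|\le\ell\,2^{\ell-b}\le\ell\,2^\ell/K^{3R+8}$.

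Furthermore, \eqref{eq:assume} gives
\[
1000(2R+4)\tau\le\frac{18000\,Rbt}{L}\le\frac{L}{4b}\le\frac{\ell}{b}-3.
\]
Thus $B^{100\tau}=\Delta^{1000(2R+4)\tau}\le\Delta^{\ell/b-3}$, and every admissible function satisfies the assumptions of Lemma~\ref{lm:hard}.

\item \emph{Charging probes to epochs.} Fix an update sequence, and let $M$ be the final memory. We define a set $X_\ell$ for each epoch, in order of increasing $\ell$.
\begin{itemize}
\item Let $D_\ell$ be the union of the sets $X_{\ell'}$ with $\ell'<\ell$.
\item Let $C_\ell$ be the set of cells outside $D_\ell$ that are written in epoch $\ell$. Then $|C_\ell|\le N$.
\item Let $M_0$ be the memory just before epoch $\ell$, with the cells of $D_\ell$ replaced by their contents in $M$.
\item Let $X_\ell$ be the set given by Theorem~\ref{th:sim} for the input $M_0,D_\ell,M,C_\ell$.
\end{itemize}
By induction, $D_\ell$ contains every cell written after epoch $\ell$. So $M$ agrees with $M_0$ outside $C_\ell$, as the theorem requires. The sets $X_\ell$ are pairwise disjoint. Hence, for some epoch $\ell$, a random query makes at most $t/(L/(3b))=\tau$ probes to $X_\ell$ in expectation.

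\item \emph{An accurate sequence has a short successful message.} A \emph{full message} for epoch $\ell$ lists $D_\ell$ with its final contents, followed by a message for the decoder of Theorem~\ref{th:sim}. Together with the signs of the other epochs, it determines $M_0$, $D_\ell$, and hence an admissible function $\omega$. Malformed full messages give $\omega=0$. Call the full message \emph{successful} if $\E_q[\omega(q)f(q)]\ge\frac1{10}$.

We have $|D_\ell|\le2K^{R+2}t_u2^{\ell-b}\le N/K$. By the previous step and Theorem~\ref{th:sim}, every accurate update sequence therefore has, for some epoch $\ell$, a successful full message of length
\[
\bigO(wN/K)=\bigO(2^\ell/\Delta^9)\le2^\ell/\Delta^8.
\]

\item \emph{Short successful messages are rare.} Fix an epoch $\ell$, the signs of all other epochs, and a bit string. Read as a full message, this string determines $\omega$ independently of $\xi^\ell$. Let $\omega'(q)=\omega(q)\prod_{\ell'\ne\ell}\chi_{\xi^{\ell'}}(q)$. Then $|\omega'|=|\omega|$ and $\omega f=\omega'\chi_{\xi^\ell}$. By Lemma~\ref{lm:hard}, the string is successful with probability at most $\exp(-2^\ell/\Delta^6)$ over $\xi^\ell$.

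We take a union bound over all epochs and all strings of length at most $2^\ell/\Delta^8$. Since $2^\ell\ge\Delta^{10}$, the probability that one of them is successful is at most
\[
\sum_\ell2^{1+2^\ell/\Delta^8}\exp(-2^\ell/\Delta^6)<\tfrac16.
\]
\end{enumerate}
The last two steps contradict the fact that the update sequence is accurate with probability at least $\frac16$.
\end{proof}

\begin{corollary}\label{cr:parity}
In the setting of Theorem~\ref{th:parity}, if $\Delta=L^{\bigO(1)}$, then $t_q=\Omega(L^2/\log^5L)$. If $\log\Delta\ge L^\epsilon$ for a constant $\epsilon>0$, then $t_q=\Omega(L^2/\log^2\Delta)$.
\end{corollary}
\begin{proof}
In the first case, $R=\bigO(\log L)$. In the second, $R=\bigO(1/\epsilon)$.
\end{proof}

A \emph{range selection} query is given $x$ and $r$, and returns the $r$th lowest point among those whose first coordinate is at most $x$.

\begin{proof}[Proof of Theorem~\ref{th:main-range}]
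Let $L=\lfloor\frac13\log n\rfloor$, and implement each activation as an insertion. (Coinciding candidates can be separated by refining the grid $L$ times.) The bounds for parity and counting follow from Corollary~\ref{cr:parity}.

For selection, let $m$ be the number of candidates. For every $y\in[0\dd U)$, we first insert a group of $m+1$ fillers, with first coordinate $-1$ and distinct second coordinates strictly between $y$ and $y+1$. The total number of points is $\bigO(U^2)$, which is less than $n$ for large $n$. Among the points with first coordinate at most $x$, exactly $y(m+1)+\cnt(x,y)$ lie below group $y$. The selection query with rank $(y+1)(m+1)$ therefore returns the $(m+1-\cnt(x,y))$th lowest filler of group $y$. This reveals $\cnt(x,y)$.
\end{proof}

\section{String Queries}\label{sec:strings}

\subsection{Problem Definition}

Let $\mathrm{Arr}$ be one of $\SA$, $\ISA$, $\LCP$, $\BWT$, $\LF$, and $\ILF$ (Definition~\ref{def:arrays}).

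\begin{framed}
\noindent\textsc{Dynamic Indexing for $\mathrm{Arr}$ Queries}
\begin{description}
\item[Input:] A text $T\in\{\zero,\one\}^n$.
\item[Update:] Given $j\in[1\dd n]$ and $c\in\{\zero,\one\}$, set $T[j]:=c$.
\item[Query:] Given $i\in[1\dd n]$, return $\mathrm{Arr}[i]$ for the current text.
\end{description}
\end{framed}

\subsection{Lower Bound}

Let $m<2U$ be the number of candidates, and denote them by $(x_e,y_e)$ for $e\in[0\dd m)$. Let $\bin(a)$ be the binary representation of $a$ using $L+3$ bits, and let $k=3(L+3)+1$. For $x\in[0\dd U)$, let $v(x)=k+U-x$, so that $v(x)>k$.

\begin{definition}[Text of a set of active candidates]\label{def:text}
A \emph{block} with height $h$ and code $P\in\{\zero,\one\}^k$ is the string $\zero^h\,\one\,P\,\one$. We use two kinds of blocks.
\begin{itemize}
\item Candidate $e$ has height $v(x_e)$ and code $\varphi_e\cdot\bin(2y_e)\cdot\bin(0)\cdot\bin(e)$. The flag $\varphi_e$ is $\zero$ if $e$ is active, and $\one$ otherwise.
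\item For all $x,y\in[0\dd U)$ and $z\in[0\dd2m+2)$, the \emph{filler} $(x,y,z)$ has code $\zero\cdot\bin(2y+1)\cdot\bin(x)\cdot\bin(z)$. Its height is $v(x)$ if $z$ is even, and $k+U+1$ if $z$ is odd.
\end{itemize}
The text $T$ is the concatenation of all blocks in a fixed order, followed by a fixed number of $\one$s.
\end{definition}

The blocks have total length $\bigO(U^4)$, and their codes are distinct. Activating a candidate is a single substitution at a fixed position.

\begin{lemma}\label{lm:reduce}
For each of the six arrays and every $(x,y)\in[0\dd U)^2$, there is an index, independent of the set of active candidates, such that the entry at this index determines the parity of $\cnt(x,y)$.
\end{lemma}
\begin{proof}
We call a quantity \emph{fixed} if it does not depend on the flags. The proof proceeds in three steps.
\begin{enumerate}
\item Let $v>k$. A run of zeros inside a code has length at most $k$. Hence the suffixes of $T$ that start with $\zero^v\one$ correspond one-to-one to the blocks of height at least $v$. We call them the \emph{$v$-suffixes} of these blocks. They occupy consecutive ranks and are ordered by the codes of their blocks. Since $T$ ends with $\one$, the suffixes smaller than all of them are exactly those starting with $\zero^{v+1}$. The number of such suffixes is fixed.

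\item Let $v=v(x)$ and $\kappa=\cnt(x,y)\in[0\dd m]$. Candidate $e$ has a $v$-suffix if and only if $x_e\le x$. Its code precedes the codes of the fillers $(x,y,z)$ if and only if it is active and $y_e\le y$. All these fillers have a $v$-suffix, and their codes are consecutive among all codes. Thus, for a fixed number $\beta$,
\[
\text{the $v$-suffix of filler $(x,y,z)$ has rank }\beta+\kappa+z\qquad(0\le z\le2m+1).
\]
Only the fillers $(x,y,z)$ with odd $z$ have a $(v+1)$-suffix. By the same argument, its rank is $\beta'+\kappa'+(z-1)/2$, where $\beta'$ is fixed and $\kappa'\in[0\dd m]$ is the number of active candidates with $x_e<x$ and $y_e\le y$.

\item Let $i=\beta+m+1$. The suffix of rank $i$ is the $v$-suffix of the filler $(x,y,z)$ with $z=m+1-\kappa\ge1$. The parity of $z$ determines that of $\kappa$. We now consider each array.
\begin{itemize}
\item $\SA[i]$ is a position inside this filler, so it determines $z$.
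\item The entry of $\ISA$ at the fixed starting position of the filler $(x,y,0)$ is $\beta+\kappa$.
\item The codes of the fillers $(x,y,z-1)$ and $(x,y,z)$ first differ in their last bit if $z$ is odd, and earlier if $z$ is even. Hence $\LCP[i]=v+k$ if and only if $z$ is odd.
\item If $z$ is odd, the height of the filler exceeds $v$, so $\BWT[i]=\zero$. If $z$ is even, the suffix starts at the beginning of a block, so $\BWT[i]=\one$.
\item If $z$ is odd, the suffix of rank $\LF[i]$ starts with $\zero^{v+1}$, so $\LF[i]<i$. If $z$ is even, it starts with $\one$, so $\LF[i]>i$.
\item Let $i'=\beta'+m$. The suffix of rank $i'$ is the $(v+1)$-suffix of the filler $(x,y,z')$ with $z'=2(m-\kappa')+1$. Hence $\ILF[i']=\beta+\kappa+z'$. As $z'$ is odd, this determines the parity of $\kappa$.\qedhere
\end{itemize}
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main-strings}]
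We may assume that $\epsilon\le1$ and that $n$ is sufficiently large. Let $L=\lfloor\frac\epsilon5\log n\rfloor$. The blocks of Definition~\ref{def:text} then have total length at most $n^\epsilon$, and we pad the text with $\one$s to length $n$. For every length, the text has at most $n^\epsilon+1$ distinct substrings of that length. Thus $\delta=\bigO(n^\epsilon)$ at all times.

Suppose that a data structure supports one of the six queries. We initialize it with the text in which all candidates are inactive. It then solves \textsc{Dynamic Range Parity}: an activation is one substitution, and by Lemma~\ref{lm:reduce} a parity query is one array query. The index to be queried and the interpretation of its entry do not depend on the updates, so they cost no probes. Since $L=\Theta(\log n)$, the claim follows from Corollary~\ref{cr:parity}.
\end{proof}

\end{document}
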